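\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OB}{\mathrm{OB}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{A maximal contact manifold in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension at least three there is a closed contact manifold to which all closed contact manifolds of that dimension are Weinstein cobordant. Lazarev found such upper bounds for finite collections and asked about infinite ones. We also show that every Weinstein domain is a subdomain of a Lefschetz fibration whose fiber depends only on the dimension. As an application, a single contact manifold has Weinstein fillings containing any prescribed Weinstein domain.
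\end{abstract}

\maketitle

\section{Introduction}

\subsection{Large Weinstein domains}

A basic problem about Weinstein domains is to decide which of them embed in which. We write $V\subset W$ if $V$ is a \emph{Weinstein subdomain} of $W$, meaning that up to Weinstein homotopy $W$ is obtained from $V$ by attaching Weinstein handles. Lazarev \cite[Theorem 1.2]{Laz} showed that finitely many almost symplectomorphic domains of dimension at least six lie in one domain with the same topology. By enumerating the domains in an almost symplectic class, he also built a Weinstein manifold of infinite type containing all of them.

No compact domain $W^{2n}$ contains every domain of its dimension, since $H_n(V)\to H_n(W)$ is injective when $V\subset W$. Our first result says that it is enough to repeat one compact piece. Given a Weinstein domain $G$ and a word $w$ in exact Lagrangian spheres of $G$, let $(G;w)$ be the total space of the Lefschetz fibration with fiber $G$ and vanishing cycles $w$.

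\begin{theorem}\label{thm:fiber}
For every $n\ge2$ there is a Lefschetz fibration $(G_0;w)$ of dimension $2n$ such that every Weinstein domain $W^{2n}$ is a Weinstein subdomain of $(G_0;w^N)$ for all large $N$.
\end{theorem}

See Theorem \ref{thm:fiber2} for a quantitative version. Giroux and Pardon \cite{GP} proved that every Weinstein domain is itself a Lefschetz fibration, with a fiber that necessarily depends on the domain. Theorem \ref{thm:fiber} removes this dependence at the price of enlarging the domain. For example, all Stein surfaces of finite type embed in Lefschetz fibrations of one fixed genus.

\subsection{Large contact manifolds}

We write $Y\le Y'$ if there is a Weinstein cobordism with negative end $Y$ and positive end $Y'$. Several earlier results point towards a largest element for this relation. Etnyre and Honda \cite{EH} showed that every contact $3$-manifold lies below a Stein fillable one. Bowden, Crowley and Stipsicz \cite{BCS} found maximal \emph{almost} contact manifolds. Lazarev \cite[Theorem 1.8]{Laz} proved that any \emph{finite} collection of contact manifolds of dimension at least five has an upper bound. Maximal elements are also known for \emph{strong} symplectic cobordisms, by an argument of Wendl; see \cite[Corollary 1.16]{Laz}. Those cobordisms contain symplectic caps and so are not exact.

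Lazarev asked which infinite collections have an upper bound \cite[Question 4.8]{Laz}, and left open whether the collection of all contact manifolds does. We show that it does. Let $\Sigma_m$ be the compact surface of genus $m$ with one boundary circle.

\begin{theorem}\label{thm:max}
For every $n\ge2$ there is a closed connected contact manifold $Y_{max}^{2n-1}$ such that $Y\le Y_{max}$ for every closed contact manifold $Y^{2n-1}$. One can take $Y_{max}=\partial(G\times\Sigma_m)$ for some Weinstein domain $G^{2n-2}$ and some $m$. For $n=2$ one can take $m=1$.
\end{theorem}

See Theorems \ref{thm:three} and \ref{thm:max2}. By \cite{CE}, the cobordisms can be made Stein. The theorem has the following consequence for fillings.

\begin{corollary}\label{cor:fillings}
Every Weinstein domain $W^{2n}$, $n\ge2$, is a subdomain of a Weinstein filling of $Y_{max}$. In particular, the Euler characteristics of the Weinstein fillings of $Y_{max}$ are unbounded.
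\end{corollary}

\begin{proof}
Attach to $W$ a cobordism from $\partial W$ to $Y_{max}$. The resulting filling $X$ has $b_n(X)\ge b_n(W)$, while $b_k(X)\le b_k(Y_{max})$ for $k<n$ and $b_k(X)=0$ for $k>n$.
\end{proof}

Contact $3$-manifolds with arbitrarily large Stein fillings were found by Baykur and Van Horn-Morris \cite{BV}. In higher dimensions, Oba \cite{Oba} and Zhou \cite{Zh} found contact manifolds with infinitely many fillings, but we know of no earlier example with unbounded Euler characteristic.

The proof of Theorem \ref{thm:max} is by induction on the dimension. Using Theorem \ref{thm:fiber}, we first show that every contact manifold lies below $\partial(G\times\Sigma_m)$ for a fixed $G$ and some $m$. It remains to bound $m$. The genus enters $\partial(F\times\Sigma_m)$ only through the piece $\partial F\times\Sigma_m$. By induction, $F$ can contain many copies of $G$ while $\partial F$ stays fixed, so a fixed amount of genus can do the work of many times as much. This lets us halve $m$ at the cost of adding one fixed piece. Repeating the step replaces $m$ by about $\log m$ fixed pieces, and the quantitative form of Theorem \ref{thm:fiber} converts these back into genus $O(\log m)$.

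We note two limitations. First, for $n\ge3$ the proof of Theorem \ref{thm:max} uses the Giroux correspondence in higher dimensions, which we quote from the preprints \cite{BCHH, BHH} as Theorem \ref{thm:giroux}. Theorem \ref{thm:fiber} and the case $n=2$ do not use it. Second, we do not control the topology of our cobordisms. We leave open whether an almost contact class, or an almost symplectic class of domains, has a maximal element for \emph{smoothly trivial} cobordisms.

Section \ref{sec:background} collects background material. We prove Theorem \ref{thm:fiber} in Section \ref{sec:weinstein} and Theorem \ref{thm:max} in Section \ref{sec:contact}.

\section{Background}\label{sec:background}

\subsection{Weinstein cobordisms}

Our general reference is \cite{CE}. Contact structures are cooriented, Weinstein structures are taken up to homotopy, and domains may be disconnected. Any union of components of a regular sublevel set is a Weinstein subdomain. We write $\widehat W$ for the completion of $W$, and $\partial_\infty\widehat W\cong\partial W$ for the space of Liouville trajectories outside the skeleton. We allow the Morse--Bott degeneracy of a factor $(T^*I,y\,dx)$, where $I$ is an interval. It is removed by adding a small form $d(y\,v(x))$.

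A \emph{cobordism over} a contact manifold $Y$ is a finite sequence of Weinstein handle attachments. If $Y$ has boundary, the handles are attached in the interior, and $Y\le Y'$ is understood relative to the boundary. The \emph{locus} of the cobordism is the set where the stable manifolds of its critical points meet $Y$. It is compact and is a finite union of isotropic submanifolds. The cobordism changes $Y$ only in an arbitrarily small neighborhood of its locus. It can therefore be transported by any contact embedding of such a neighborhood, and isotopic embeddings give homotopic cobordisms. Cobordisms with disjoint loci can be attached in either order.

\begin{theorem}[{\cite[Theorems 2.1 and 1.8, Corollary 1.11]{Laz}}]\label{thm:laz}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $Y\le Y_1$ and $Y\le Y_2$, then $Y_1$ and $Y_2$ have a common upper bound.
\item For $n\ge3$, any two closed contact $(2n-1)$-manifolds have a common upper bound. In particular, each lies below a Weinstein fillable one.
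\item For $n\ge3$, some contact structure on $S^{2n-1}$ has two Weinstein fillings that are not homotopy equivalent.
\end{enumerate}
\end{theorem}

Part (a) is Lazarev's stacking construction. Its proof makes the two loci disjoint by a small isotopy, so it applies when $Y$ has boundary.

\subsection{Markings and sums}

A \emph{marking} of $Y^{2n-1}$ by a Weinstein domain $H^{2n-2}$ is an embedding of $H$ as a Weinstein hypersurface: some contact form restricts to the Liouville form of $H$. We consider markings up to isotopy and up to shrinking $H$ towards its skeleton. The Reeb flow provides disjoint parallel copies. A cobordism whose locus misses the skeleton carries the marking to its positive end, and we then write $(Y,H)\le(Y',H)$. By general position, any cobordism does this after a small isotopy.

Let $\Gamma(H)$ be the group of isotopy classes of compactly supported exact symplectomorphisms of $\widehat H$. For a surface we use the ordinary mapping class group. Let $\OB(H,\phi)$ be the open book with monodromy $\phi\in\Gamma(H)$, and put
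\[
S(H,m)=\partial(H\times\Sigma_m).
\]
Both are marked by a page, where a \emph{page} of $\partial(H\times\Sigma)$ is $H\times\{\theta\}$ with $\theta\in\partial\Sigma$. We use the following properties of the Liouville connect sum; see \cite{Av1} and \cite[Section 3]{El}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Given two disjoint markings by $H$, attaching $H\times T^*[0,1]$ is a Weinstein cobordism whose locus is the union of the two skeleta. If the markings lie in $Y$ and $Y'$, its positive end is the \emph{sum} $Y\#_HY'$. Sums are monotone for marked cobordisms. If $H\subset G$, then $Y\#_HY'\le Y\#_GY'$.
\item\label{S2} Summing $\partial(H\times\Sigma)$ along two pages attaches a $1$-handle to $\Sigma$. The manifold $S(H,0)$ is a unit for $\#_H$, and summing along pages composes monodromies. The sum of two singly marked manifolds is marked again by a parallel copy. Thus $S(H,m)\#_HS(H,m')=S(H,m+m')$.
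\item\label{S3} A \emph{neck} in a Liouville manifold is a region $(\widehat H\times T^*I,\lambda_H+y\,dx)$. A neck in a contact manifold is a region $\partial_\infty(\widehat H\times T^*I)$. Cutting a closed contact manifold along a separating neck and capping both sides in the standard way presents it as a sum along $H$.
\end{enumerate}

We write $t_V$ for the positive Dehn twist along $V$. A product of such twists is called \emph{positive}. On a surface we only allow homologically nontrivial curves.

\begin{lemma}\label{lem:comm}
Let $H\subset G$ and $\phi\in\Gamma(H)$. Suppose that $\phi\psi$ is a product of $h$ commutators in $\Gamma(G)$ for some positive $\psi$. Then $(\OB(H,\phi),H)\le(S(G,h),H)$.
\end{lemma}

\begin{proof}
Summing with $S(G,0)$ along $H$ gives $\OB(G,\phi)$, and Legendrian surgeries on pages give $\OB(G,\phi\psi)$. There is a $G$-bundle over $\Sigma_h$, trivial near $\partial G$, whose monodromy along $\partial\Sigma_h$ is $(\phi\psi)^{-1}$. It is a Weinstein domain, since it is obtained from $G\times D^2$ by $2h$ sums along suitably parametrized pages. By \ref{S2}, summing $\OB(G,\phi\psi)$ with its boundary gives $S(G,h)$. All these operations avoid a parallel copy of $H$.
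\end{proof}

\subsection{Lefschetz fibrations and open books}

We abbreviate ``strictly plurisubharmonic'' to \emph{spsh}. A \emph{Stein Lefschetz fibration} \cite{GP} is a holomorphic map from a compact complex manifold with corners to a disk, which is a fibration away from finitely many nondegenerate interior critical points with distinct values, and whose horizontal boundary is the regular zero set of an spsh function. Smoothing the corners gives a Stein domain. By \cite[Theorem 1.5 and Section 6]{GP}, this domain is $(G;w)$, where $G$ is a regular fiber and $w$ is the word of vanishing cycles, and every Weinstein domain arises in this way. We also write $w$ for the product of the corresponding twists, so that $\partial(G;w)=\OB(G,w)$.

An open book is \emph{strongly Weinstein} if all its pages are Weinstein, with birth-death points allowed. The boundary of a Stein Lefschetz fibration is an example. A \emph{positive stabilization} attaches a handle to the page along the boundary of a regular Lagrangian disk, and composes the monodromy with the twist along the resulting sphere.

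\begin{theorem}[{\cite{BCHH}, \cite[Sections 1.1 and 1.2]{BHH}}]\label{thm:giroux}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every compact contact manifold with Weinstein convex boundary is supported by a strongly Weinstein partial open book.
\item Two strongly Weinstein open books supporting the same closed contact manifold have a common iterated positive stabilization, up to Weinstein homotopy and conjugation.
\end{enumerate}
\end{theorem}

For this form of (b), see also \cite[Theorem 2.12]{BRW}. We apply (a) to the complement of a standard neighborhood $H\times[-\epsilon,\epsilon]$ of a marking. Gluing the neighborhood back completes the partial pages. So \emph{every marking is a Weinstein subdomain of a page of a strongly Weinstein open book}.

\section{Embedding Weinstein domains}\label{sec:weinstein}

\subsection{Weinstein domains in complete intersections}

For a Weinstein domain $W$ and a Stein manifold $X$, we write $W\prec X$ if $W$ is a Weinstein subdomain of a regular sublevel set of an exhausting spsh function on $X$. We call that sublevel set a \emph{witness}. The next lemma shows that the function does not matter and that the relation survives perturbation.

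\begin{lemma}\label{lem:persist}
Suppose that $W\prec X$.
\begin{enumerate}[label=(\alph*)]
\item Let $\rho$ be an exhausting spsh function on an open subset of $X$ containing a witness. Then $W\subset\{\rho\le R\}$ for all large regular values $R$.
\item Let $\mathcal A$ be Stein and let $P:\mathcal A\to\C^s$ be holomorphic. Suppose that $X$ is a union of components of $P^{-1}(0)$ along which $dP$ is onto. Then there are a compact $K\subset\mathcal A$ and $\delta>0$ with the following property. Let $K'\supset K$ be compact, and identify a neighborhood of $K'$ with an open subset of a Stein manifold $\mathcal A'$ in which $K'$ is holomorphically convex. If $0$ is a regular value of a holomorphic map $P':\mathcal A'\to\C^s$ and $|P'-P|<\delta$ on $K$, then $W\prec P'^{-1}(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\{\rho_1\le c\}$ be the witness, and take $R$ with $\rho<R-1$ on it. For large $C$, a regularized maximum of $\rho_1$ and $C(\rho-R+1)$ is spsh on $\{\rho\le R\}$. It agrees with the second function near the boundary and has the witness as a sublevel set. Linear interpolation with the second function gives the required Weinstein homotopy.

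(b) Fix an exhausting spsh function $\rho$ on $\mathcal A$. By (a), some $X\cap\{\rho\le c\}$ is a witness. Put $K=\{\rho\le c+1\}$. Since $K'$ is holomorphically convex, $\mathcal A'$ has an exhausting spsh function $\rho'$ equal to $\rho$ near $K'$: cut $\rho$ off and add a suitable plurisubharmonic exhaustion vanishing near $K'$. For small $\delta$, the part of $P'^{-1}(0)\cap\{\rho\le c\}$ near the witness is a small deformation of the witness. It is a union of components of a sublevel set of $\rho'$ on $P'^{-1}(0)$, which is regular after a small change of $c$.
\end{proof}

\begin{lemma}\label{lem:format}
Let $n\ge1$ and $M=2n+1$. There are a smooth connected affine variety $Q$ and a regular map $\kappa:Q\to\C^s$, with $\dim_\C Q+M-s=n$, such that for every Weinstein domain $W^{2n}$,
\[
W\prec\{(z,a)\in Q\times\C^M:\kappa(z)=\Phi(a)\}
\]
for some polynomial map $\Phi:\C^M\to\C^s$ for which this set is cut out transversely.
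\end{lemma}

\begin{proof}
Let $Q$ consist of the triples $(\sigma,\nu,k)$ in which $\sigma$ is an idempotent $M\times M$ matrix of rank $M-n$, $\nu$ is a matrix commuting with $\sigma$, and $k\in\ker\sigma$. It is smooth of dimension $M^2+n$. Put $\kappa(\sigma,\nu,k)=(\sigma+\nu,k)$, so that $s=M^2+M$.

By \cite{CE} we have $W\prec X$ for some Stein manifold $X$, which we embed properly in $\C^M$. By Cartan's Theorem B there is a holomorphic matrix function $\pi$ on $\C^M$ that is idempotent along $X$ with kernel $TX$. By the same theorem there is a holomorphic map $f:\C^M\to\C^M$ with $f=0$ and $df=\pi$ along $X$. Put $\Phi=(\pi,f)$.

The points $(\pi(a),0,0,a)$ with $a\in X$ form a closed copy of $X$ in $\{\kappa=\Phi\}$. At such a point, the variations of $\sigma$ and $\nu$ are the block off-diagonal and block diagonal matrices. The variations of $k$ fill $\ker\pi(a)$, and $df$ has image $\operatorname{im}\pi(a)$. Hence $d(\kappa-\Phi)$ is onto, and the copy of $X$ is a union of components of the zero set. Now replace $\Phi$ by a Taylor polynomial plus a small generic constant, and apply Lemma \ref{lem:persist}(b).
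\end{proof}

\subsection{Moving the degree into one variable}

The degree of $\Phi$ depends on $W$. We will move all of it into a single variable, which then serves as the base of a Lefschetz fibration. To do so, we deform a torsion line bundle over an abelian variety to the trivial bundle. This is an algebraic relative of Polterovich's linear trick on tori, which underlies Guth's embeddings of polydisks \cite{Gu}.

\begin{proposition}\label{prop:degree}
Let $Q$ be a smooth connected affine variety and let $\mathcal U$ be a finite-dimensional space of regular functions on $Q$. Let $M,s\ge1$ satisfy $n:=\dim_\C Q+M+1-s\ge2$. There is a Lefschetz fibration $(G;w)$ of dimension $2n$, and for each $d$ an integer $q=q(d)$, with the following property. Suppose that
\[
P:Q\times\C^M_a\times\C_x\to\C^s
\]
has $0$ as a regular value, and that its components are polynomials with coefficients in $\mathcal U$, of degree at most $d$ in $a$ and at most $m$ in $x$. If $W\prec P^{-1}(0)$, then $W\subset(G;w^N)$ for $N=q(m+1)$.
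\end{proposition}

\begin{proof}
Choose a smooth projective compactification $\overline Q$ whose boundary is a simple normal crossing divisor and is the support of an effective very ample divisor $D_Q$. After enlarging $D_Q$ and $\mathcal U$, we may assume that $\mathcal U=H^0(\overline Q,D_Q)$.

Let $A=(\C/\Z[i])^M$ and let $\Theta\subset A$ be the sum of the divisors $\{a_k=0\}$. For $t\in\R^M$, let $L_t\to A$ be the flat line bundle obtained from $\C^M\times\C$ by the identifications
\[
(a,u)\sim(a+\ell,\;e^{2\pi i\,t\cdot\operatorname{Re}\ell}\,u),\qquad \ell\in\Z[i]^M .
\]
Its total space $A_t$ over $A\setminus\Theta$ is affine. Let $\mathcal V_t$ be the space of functions on $A_t$ of the form
\[
\sum_{j=0}^N\vartheta_j(a)\,u^j,\qquad \vartheta_j\in H^0\big(A,L_t^{-j}(3\Theta)\big).
\]

\emph{Step 1: approximation in a torsion bundle.}
Choose pairwise coprime integers $q_1,\dots,q_M>d$. Put $q=q_1\cdots q_M$ and $t_1=(1/q_1,\dots,1/q_M)$. Then $u^q$ is a function on $A_{t_1}$. By the Chinese remainder theorem, the bundles $L_{t_1}^{-j}$ with $0\le j<q$ correspond to all the characters of the deck group of
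\[
\widetilde A=\prod_k\C/(q_k\Z+i\Z)\longrightarrow A .
\]
So the sums $\sum_{j<q}\vartheta_j$ are all the meromorphic functions on $\widetilde A$ with poles bounded by the preimage of $3\Theta$. This space is a tensor product of complete linear systems of degrees $3q_k$ on elliptic curves, so it generates $d$-jets. Fix $a_0\in\C^M$ not lying over $\Theta$. For every multi-index $\gamma$ with $|\gamma|\le d$ we obtain a function $s_\gamma=\sum_{j<q}\vartheta_ju^j$ with
\[
s_\gamma(a_0+a,1)=a^\gamma+O(|a|^{d+1}).
\]

Consider the chart $(a,x)\mapsto\big(a_0+\epsilon a,\,(1+\epsilon^{d+1}x)^{1/q}\big)$ on $A_{t_1}$. In this chart $x=\epsilon^{-d-1}(u^q-1)$, and $\epsilon^{-|\gamma|}s_\gamma\to a^\gamma$ uniformly on compact sets as $\epsilon\to0$. Substituting these functions for $x$ and $a^\gamma$ in $P$ gives elements of $(\mathcal U\otimes\mathcal V_{t_1})^s$ that converge to $P$ in the chart. For small $\epsilon$, the image of a fixed closed polydisk is a small coordinate polydisk, so it is holomorphically convex in $A_{t_1}$. By Lemma \ref{lem:persist}(b), we have $W\prec P'^{-1}(0)$ for generic $P'$ in a nonempty open subset of $(\mathcal U\otimes\mathcal V_{t_1})^s$.

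\emph{Step 2: deformation to the trivial bundle.}
Let $\overline A_t\to A$ be the $\mathbb P^1$-bundle completing $L_t$, with section at infinity $A_\infty$. Then $\mathcal U\otimes\mathcal V_t$ is the complete linear system of the divisor
\[
D_t=D_Q+3\Theta+NA_\infty\quad\text{on }\overline Q\times\overline A_t .
\]
This divisor is ample and base point free. Its support has simple normal crossings, and its complement is $Q\times A_t$. The dimension of $\mathcal V_t$ is independent of $t$, so these spaces form a smooth vector bundle over $\R^M$.

Call an $s$-tuple of sections \emph{transverse} if its restriction to each stratum, including the open one, is transverse to zero. This is an open condition. By Bertini's theorem, for each $t$ it defines a nonempty Zariski open set, which is connected. Hence there is a smooth path of transverse tuples $P_t$, with $t$ running from $t_1$ to $0$, that starts at a tuple from Step 1.

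Choose positively curved metrics on $\mathcal O(D_t)$ smoothly in $t$, and let $\rho_t$ be minus the logarithm of the norm of the canonical section. Each $P_t^{-1}(0)$ is the complement of a normal crossing divisor in a smooth projective variety. So the critical points of $\rho_t$ on it lie in a compact set, uniformly in $t$; see \cite[Section 4b]{Se}. For large $R$, the domains $P_t^{-1}(0)\cap\{\rho_t\le R\}$ therefore form a Weinstein homotopy. By Lemma \ref{lem:persist}(a), $W\prec P_0^{-1}(0)$.

\emph{Step 3: the Lefschetz fibration.}
Put $Z=Q\times(A\setminus\Theta)$ and $\overline Z=\overline Q\times A$. Let $D$ be a $3$-jet ample multiple of $D_Q+3\Theta$, and put $\mathcal B=H^0(\overline Z,D)^s$. Fix a transverse tuple $g\in H^0(\overline Z,2D)^s$, and define $\rho_Z$ from $D$ as in Step 2. None of these choices depends on $d$, $m$ or $P$.

For $b\in\mathcal B$, let $Z_b=\{z\in Z:g(z)=b(z)\}$. As sections of $\mathcal O(2D)$, the tuples $g-b$ and $g$ agree on the boundary of $\overline Z$. So the closure of $Z_b$ is smooth near the boundary and transverse to its strata. Consequently, for $b$ in a bounded set, the singular points of $Z_b$ and the critical points of $\rho_Z|_{Z_b}$ lie in a fixed compact set. The singular members are parametrized by a hypersurface $\Delta\subset\mathcal B$. By jet ampleness, outside a subvariety $\Delta'$ of codimension two in $\mathcal B$, the hypersurface $\Delta$ is smooth and the singular members have a single node.

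For a polynomial map $\beta:\C\to\mathcal B$ of degree at most $N$, put
\[
X_\beta=\{(z,u)\in Z\times\C: z\in Z_{\beta(u)}\}.
\]
Call $\beta$ \emph{good} if it avoids $\Delta'$ and meets $\Delta$ at $N\deg\Delta$ distinct values of $u$. Good maps form a Zariski open set. If $\beta$ is good, then for $R_1$ large, $R$ larger and $\eta>0$ small, the function $u$ is a Stein Lefschetz fibration on
\[
X_\beta\cap\{|u|\le R_1,\ \rho_Z+\eta|u|^2\le R\}.
\]
The constants can be chosen uniformly along a path of good maps, so the resulting Weinstein domain is independent of $\beta$.

Fix a generic line $b_0+ub_1$ in $\mathcal B$ with $b_0\notin\Delta$, and let $(G;w)$ be its Lefschetz fibration. The map $b_0+u^Nb_1$ is good. Its fibration is the pullback by $u\mapsto u^N$, which is $(G;w^N)$.

Finally, $P_0$ is a polynomial map $\C\to\mathcal B$ of degree at most $N$, and $X_{P_0/\epsilon}=\{P_0-\epsilon g=0\}$. By Lemma \ref{lem:persist}(b), $W\prec X_\beta$ when $\epsilon$ is small and $\beta$ is a good map close to $P_0/\epsilon$. By Lemma \ref{lem:persist}(a), $W\subset(G;w^N)$.
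\end{proof}

The following result implies Theorem \ref{thm:fiber}, since $(G_0;w^N)\subset(G_0;w^{N+1})$.

\begin{theorem}\label{thm:fiber2}
For every $n\ge2$ there is a Lefschetz fibration $(G_0;w)$ of dimension $2n$ such that:
\begin{enumerate}[label=(\alph*)]
\item every Weinstein domain $W^{2n}$ is a subdomain of $(G_0;w^N)$ for some $N$;
\item for every Weinstein domain $H^{2n-2}$ there is an integer $C$ such that $H\times\Sigma_m\subset(G_0;w^{Cm})$ for all $m\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), combine Lemma \ref{lem:format} and Proposition \ref{prop:degree}, using the last coordinate of $\C^M$ as $x$. For (b), apply Lemma \ref{lem:format} to $H$. This gives
\[
H\times\Sigma_m\prec\{(z,v,a,x):\kappa(z)=\Phi(a),\ v^2=x^{2m+1}+1\},
\]
where $\Phi$ is independent of $m$. Apply Proposition \ref{prop:degree} to the variety $Q\times\C_v$, with $\mathcal U$ spanned by $1$, $v^2$ and the components of $\kappa$. These data depend only on $n$, and we get $N=q(\deg\Phi)\cdot(2m+2)$. To obtain one fibration for both parts, take the boundary connected sum of the two fibers and concatenate the two words.
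\end{proof}

\section{Bounding contact manifolds}\label{sec:contact}

\subsection{Dimension three}

We start the induction with the case $n=2$ of Theorem \ref{thm:max}. The commutator in the proof is adapted from Baykur, Korkmaz and Monden \cite{BKM}; see also \cite{BV}.

\begin{theorem}\label{thm:three}
There is a compact connected surface $G$ such that $Y\le S(G,1)$ for every closed contact $3$-manifold $Y$.
\end{theorem}

\begin{proof}
By \cite{EH}, $Y$ lies below a Weinstein fillable manifold. So $Y\le\OB(G_0,w^N)$ for some $N$, by Theorem \ref{thm:fiber2}(a). After attaching $1$-handles, we may assume that $\partial G_0$ is connected. The vanishing cycles are exact, so they are nonseparating.

Embed $G_0$ in a surface $G_1$ of genus $g=g(G_0)+2\ge3$ with two boundary circles, and let $d_1,d_2$ be parallel to these circles. Choose disjoint curves $c_1,c_2\subset G_1\setminus G_0$ with connected complement. Put
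\[
\chi=t_{c_1}^{-1}t_{c_2}^{-1}t_{d_1}t_{d_2}.
\]
If $c\subset G_0$ is nonseparating, then $c_1\cup c_2\cup c$ has connected complement. So $c_1,c_2,c$ are the first, third and fifth members of a chain $e_1,\dots,e_{2g+1}$ that fills $G_1$. The chain relation \cite{FM} reads $t_{d_1}t_{d_2}=(t_{e_1}\cdots t_{e_{2g+1}})^{2g+2}$. Any subword of a positive word can be moved to the front by conjugating the other letters. Hence $\chi$ is $t_c$ times a positive element. For the same reason, $\chi^\ell$ is $w^N$ times a positive element, where $\ell$ is the length of $w^N$.

Let $G$ be $G_1$ with a $1$-handle joining its two boundary circles. Both $d_1\cup c_1$ and $c_2\cup d_2$ have connected complement in $G$. So some $f\in\Gamma(G)$ takes $(d_1,c_1)$ to $(c_2,d_2)$. The four twists commute, and therefore
\[
\chi^\ell=\big[\,t_{d_1}^\ell t_{c_1}^{-\ell},\,f\,\big].
\]
Lemma \ref{lem:comm} gives $\OB(G_0,w^N)\le S(G,1)$, and $G$ is independent of $N$.
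\end{proof}

For the rest of the paper we assume that $n\ge3$.

\subsection{Trading handles for genus}

A \emph{dual} of a Lagrangian sphere $V\subset G$ is a Lagrangian disk with Legendrian boundary in $\partial G$ that meets $V$ transversely in exactly one point. Having a dual is invariant under Weinstein homotopy. By general position, it persists when handles are attached to $G$. The sphere created by a stabilization has a dual, namely the cocore of the new handle.

\begin{lemma}\label{lem:dual}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The vanishing cycles of a Stein Lefschetz fibration have duals.
\item If $V_1,\dots,V_r\subset G$ have duals, then the twists $t_{V_i}$ are conjugate to each other in $\Gamma(G')$ for some $G'\supset G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\rho\le0$ be the spsh function defining the horizontal boundary, and let $z$ be holomorphic Morse coordinates at a critical point. As in the proof of Lemma \ref{lem:persist}(b), there is a global spsh function $\psi$ equal to $|z|^2$ near that point. For $0<\epsilon\ll\delta\ll1$, a regularized maximum of $\rho$ and $\epsilon\psi-\delta$ equals $\rho$ near the horizontal boundary and $\epsilon|z|^2-\delta$ near the critical point. Deform $\rho$ linearly to this function. In a nearby fiber, the vanishing cycle is now a Morse--Bott local minimum. A generic cotangent fiber, extended by the Liouville flow, is a dual.

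(b) By induction we may take $r=2$. Attach handles along the boundaries of duals of $V_1$ and $V_2$. This closes the duals up to spheres $V_i'$ that meet $V_i$ once. Join the cocores of the two new handles across a Weinstein $1$-handle, and close up the resulting disk with one more handle. We get a sphere that meets each of $V_1'$ and $V_2'$ once. Twists along spheres meeting transversely once satisfy the braid relation, so they are conjugate.
\end{proof}

The next proof uses a relation between positive words of different lengths. Avdek \cite{Av2} showed that such relations exist in all dimensions, also by convex hypersurface theory. We derive one here because we need the spheres to have duals.

\begin{proposition}\label{prop:genus}
For every closed marked contact manifold $(Y^{2n-1},H)$ there are a Weinstein domain $G\supset H$ and $h\ge1$ such that $(Y,H)\le(S(G,h),H)$.
\end{proposition}

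\begin{proof}
A Weinstein filling of $S^{2n-1}$ is $(n-1)$-connected, so it is homotopy equivalent to a wedge of $n$-spheres. The two fillings in Theorem \ref{thm:laz}(c) therefore have different Euler characteristics. Present them as Stein Lefschetz fibrations and apply Theorem \ref{thm:giroux}(b) to their boundaries. We get a page $G_1$ and positive words $w_1,w_2$ with $w_1=w_2$ in $\Gamma(G_1)$. All their spheres have duals. For an open book with a positive word of length $\ell$, the number $\chi(\text{page})+(-1)^n\ell$ is unchanged by stabilization. Initially it is the Euler characteristic of the filling. So the lengths of $w_1$ and $w_2$ differ by some $e>0$.

By Theorem \ref{thm:laz}(b), we may assume that $Y$ is connected and Weinstein fillable. Then $Y$ has one strongly Weinstein open book with $H$ in a page, and another that bounds a Stein Lefschetz fibration. A common stabilization gives $Y=\OB(G_2,v)$, where $H\subset G_2$ and $v$ is a positive word whose spheres have duals.

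By Lemma \ref{lem:dual}(b), there is $G\supset G_1\sqcup G_2$ such that all the letters of $w_1$, $w_2$ and $v$ are conjugate in $\Gamma(G)$. Their common class in the abelianization is killed by $e$. Hence $v\cdot v^{e-1}$ is a product of commutators, and Lemma \ref{lem:comm} applies.
\end{proof}

Let $T$ be a closed contact manifold with two disjoint markings by $H$, called left and right. Given closed manifolds $J_1,J_2$ marked by $H$, the \emph{chain} $J_1\#T^m\#J_2$ is formed by placing $J_1$, then $m$ copies of $T$, then $J_2$ in a row and summing along adjacent markings.

\begin{corollary}\label{cor:chain}
There are $G\supset H$ and $h\ge1$, depending only on $T$, with the following property. For any $J_1,J_2$ there is a manifold $J$ marked by $G$ such that
\[
J_1\#T^m\#J_2\ \le\ J\#_GS(G,hm)\qquad\text{for all }m\ge1 .
\]
The complement in $J_1$ of a neighborhood of its marking is carried unchanged into $J$.
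\end{corollary}

\begin{proof}
By \ref{S2}, each of the $m+1$ sums in the chain can be described by attaching its two markings to two pages of a copy of $\partial(H\times D^2)$. Join the $m+1$ disks into one disk by $1$-handles, so that the occupied pages appear in the same order as in the chain. This is a cobordism, by \ref{S1} and \ref{S2}.

The two markings of each copy of $T$ are now adjacent on the boundary of the disk. Let $T^\circ$ be obtained by attaching both markings of $T$ to pages of $\partial(H\times D^2)$, and mark it by a third page. Then the new manifold is the sum $J_1\#_HT^\circ\#_H\cdots\#_HT^\circ\#_HJ_2$ of singly marked manifolds.

By Proposition \ref{prop:genus}, $(T^\circ,H)\le(S(G,h),H)$ for some $G$ and $h$. By \ref{S1}, the sum lies below $J_1\#_HS(G,hm)\#_HJ_2$. We take $J=J_1\#_HS(G,0)\#_HJ_2$, marked by a page of $S(G,0)$.
\end{proof}

\subsection{Upper bounds relative to the boundary}

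We need a version of Theorem \ref{thm:laz}(b) with boundary. Its proof combines stacking with the bordism argument of \cite{BCS}.

\begin{proposition}\label{prop:relative}
Let $M_1,M_2$ be compact contact $(2n-1)$-manifolds that are identified near their boundaries. Then they have a common upper bound relative to the boundary.
\end{proposition}

\begin{proof}
Write $M\sim M'$ if $M$ and $M'$ have a common upper bound. By Theorem \ref{thm:laz}(a), this is an equivalence relation. After attaching $1$-handles, we may assume that all manifolds are connected. We work relative to the boundary throughout.

Let $S$ be any contact sphere. By Theorem \ref{thm:laz}(b), $S$ and the standard sphere have a common upper bound. Taking connected sums away from the loci shows that $M\sim M\#S$.

Next let $\xi_1,\xi_2$ be contact structures on $M$ that induce the same stable complex structure. The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. So $\xi_1$ and $\xi_2$ are homotopic as almost contact structures outside a ball. By \cite{BEM}, every almost contact structure on the sphere is realized by an overtwisted contact structure. Thus $\xi_1$ and $\xi_2$ become overtwisted and homotopic after connected sums with suitable contact spheres. They are then isotopic by \cite[Theorem 1.2]{BEM}. Hence $(M,\xi_1)\sim(M,\xi_2)$.

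Complex bordism vanishes in odd degrees \cite{Mi}, so there is a connected stably complex bordism from $M_1$ to $M_2$. Order its handles by index, and let $M$ be the level just above those of index $n$. Then $M$ is obtained from each $M_i$ by handles of index at most $n$. By the connectivity above, the stable complex structure on each half of the bordism comes from an almost complex structure extending the one given along $M_i$. Eliashberg's existence theorem \cite[Theorem 13.1]{CE}, whose proof is local to the handles, gives $M_i\le(M,\xi_i)$. The structures $\xi_1$ and $\xi_2$ induce the same stable complex structure, so $M_1\sim M_2$.
\end{proof}

\subsection{Making a cobordism periodic}

Fix a Weinstein domain $F_0^{2n-2}$ with boundary $(B,\alpha)$. Let $R^t$ be the Reeb flow of $\alpha$, and put $S^1=\R/\Z$. We give $\Sigma_m$ area $\frac12$ and identify the end of $\widehat\Sigma_m$ with $\{p\ge\frac12\}\subset(T^*S^1,p\,d\theta)$.

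Let $F$ be any Weinstein filling of $B$. Then $S(F,m)=\partial_\infty(\widehat F\times\widehat\Sigma_m)$ contains the open set $(B\times\widehat\Sigma_m,\alpha+\lambda_{\Sigma_m})$. Its complement is the product of the skeleton of $F$ with $S^1$, and there we put $p=\infty$. The piece $\{p\ge2\}$ of $S(F,m)$ is independent of $m$. The complementary piece
\[
U_m=B\times\big(\Sigma_m\cup\{\tfrac12\le p\le2\}\big)
\]
is independent of $F$. The main result of this subsection is that $U_m$ costs an amount of genus that is linear in $m$, with a slope that does not depend on what is glued to it.

\begin{proposition}\label{prop:key}
There are a Weinstein domain $G'$ and $h\ge1$, depending only on $F_0$, with the following property. Let $M$ be a compact contact manifold that is identified near its boundary with $B\times\{p\ge2\}$. Then $M$ embeds in a closed contact manifold $J$, with a marking by $G'$ disjoint from $M$, such that
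\[
M\cup U_m\ \le\ J\#_{G'}S(G',hm)\qquad\text{for all }m\ge1,
\]
by a cobordism whose locus misses $M$.
\end{proposition}

The proof needs a way to make a cobordism a product along a neck. Let $I_\pm\subset S^1$ be disjoint short arcs centered at $\theta_\pm$. Over them, use the coordinates $(x,y)=\pm(\theta-\theta_\pm,p)$, with $x$ in an interval $I$ around $0$. Let
\[
\mathcal X=(\widehat F_0\times T^*S^1)\sqcup\mathcal X',
\]
where $\mathcal X'$ is a completed Weinstein domain. The part over $I_+\cup I_-$ is a neck $\widehat H_0\times T^*I$ with $H_0=F_0\sqcup F_0$. It separates $\mathcal X$ into a left side $\{x<0\}$, to which we assign $\mathcal X'$, and a right side. Let $f:S^1\to\R$ equal $-\frac12$ on $I_\pm$, let $K'\subset\partial_\infty\mathcal X'$ be compact, and put
\[
K=\{-\infty\le p\le f(\theta)\}\sqcup K'\subset\partial_\infty\mathcal X .
\]

\begin{lemma}\label{lem:straight}
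Let $E$ be a cobordism over $\partial_\infty\mathcal X$ whose locus misses $K$. After a homotopy through such cobordisms, and after shrinking $I$, the neck extends across $E$ to a separating neck $\widehat H\times T^*I$. Here $H$ is obtained by attaching a cobordism $E'$ to $H_0$.
\end{lemma}

\begin{proof}
We extend the neck over one handle at a time. Suppose that it has been extended to $\widehat H\times T^*I$, and let $\Lambda\cong S^{k-1}$ be the next attaching sphere. Isotopies of $\Lambda$ that avoid $K$ extend to ambient contact isotopies supported away from $K$, and these carry the later handles along.

Perturb $\Lambda$ so that it is transverse to $\{x=0\}$ and misses the two copies of the skeleton of $H$ in that hypersurface. For small $x$, it then lies in $(\partial H\times T^*I,\alpha_H+y\,dx)$ and has the form
\[
\{(\ell_x(v),\,x,\,y(v,x)):v\in\Lambda'\},\qquad y=-\alpha_H(\partial_x\ell_x),
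\]
where $\Lambda'=\Lambda\cap\{x=0\}$. The vector $\partial_y$ is not tangent to $\Lambda$, because $\Lambda$ is isotropic and $dx|_\Lambda\ne0$. So each $\ell_x:\Lambda'\to\partial H$ is an isotropic immersion. Since $2\dim\Lambda'<\dim\partial H$, it is an embedding after a further perturbation.

Choose a function $\mu$ that is constant near $0$, equals $x$ outside a small interval, and satisfies $0\le\mu'\le1+\eta$. Replace the parametrization above by
\[
\big(\ell_{\mu(x)}(v),\ x,\ \mu'(x)\,y(v,\mu(x))\big).
\]
Linear interpolation from $x$ to $\mu$ gives an isotropic isotopy. Since $f$ is a negative constant on $I_\pm$, the complement of $K$ in $\partial H\times T^*I$ is preserved by changing $x$ and by multiplying $y$ by a number in $[0,1]$. This complement is open and $\Lambda$ is compact, so the isotopy avoids $K$ when $\eta$ is small. After shrinking $I$, we have $\Lambda=\Lambda'\times I$ in the neck. We may also take the framing and the standard neighborhood of $\Lambda$ to be products there.

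The hypersurface $\Lambda'$ divides $\Lambda$ into its left and right parts. Extend this division across the core $D^k$ by a hypersurface $D'$ with $\partial D'=\Lambda'$, and choose a neighborhood $D'\times I$ extending $\Lambda'\times I$. The handle is a neighborhood of $D^k$ in $T^*D^k\times\C^{n-k}$. Its Liouville field is the radial field plus the cotangent lift of a small gradient field on $D^k$ that points inward along the boundary. Any two such gradient fields give homotopic cobordisms. We choose one that is pulled back from $D'$ on $D'\times I$. The neck then extends over the handle, with $H$ replaced by $H\cup(T^*D'\times\C^{n-k})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
\emph{Step 1: separating $M$ from the genus.}
Apply Proposition \ref{prop:relative} to
\[
M_1=B\times\{1\le p\le2\},\qquad M_2=\big(S(F_0,0)\cap\{p\ge1\}\big)\sqcup U_0 .
\]
Let $E$ be the resulting cobordism over $M_2$. It depends only on $F_0$. Replacing $M_1$ by $M_2$ inside $M\cup U_m$ produces $S(F_0,m)\sqcup(M\cup U_0)$. Let $Y_m$ be the result of attaching $E$ to this manifold. Then $M\cup U_m\le Y_m$, by a cobordism whose locus lies in $M_1$.

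We will show that $Y_m$ is a chain $J_1\#T^m\#J_2$, where $T$ depends only on $E$, the ends are independent of $m$, and $M\subset J_1$. Corollary \ref{cor:chain} then completes the proof.

\emph{Step 2: straightening $E$.}
Give the plane $\widehat\Sigma_0$ a Liouville form whose skeleton is a segment, with a neck $T^*I$ along a short interior arc. Identify the complement of the skeleton with $\{p>0\}$, so that the two halves $\{\pm y>0\}$ of the neck lie over short arcs $I_\pm$ as above. Choose $f\le1$ with $f=-\frac12$ on $I_\pm$ and $\int f\,d\theta=\frac12$.

We regard $E$ as a cobordism over $\partial_\infty\mathcal X$, with $\mathcal X'=\widehat F_0\times\widehat\Sigma_0$ and $K'=\{p\ge2\}$, and apply Lemma \ref{lem:straight}. Over $I_\pm$, the new locus is $\Lambda_\pm\times I\times\{y=0\}$, where $\Lambda_+\sqcup\Lambda_-\subset B\sqcup B$ is the locus of $E'$.

This homotopy may leave $\{p>\frac12\}$, so we shift it back. Let $g:S^1\to\R$ satisfy $g'=\frac12-f$. The maps
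\[
\Psi_t(b,\theta,p)=\big(R^{-tg(\theta)}b,\ \theta,\ p+tg'(\theta)\big),\qquad 0\le t\le1,
\]
form a contact isotopy of $B\times T^*S^1$, which we cut off slowly at very large $p$. Each $\Psi_t$ maps $\{p>1\}$ into $\{p>\frac12\}$, and $\Psi_1$ maps $\{p>f\}$ onto $\{p>\frac12\}$. So $E$ is homotopic, within $\{p>\frac12\}\sqcup U_0$, to the image of the straightened cobordism under $\Psi_1$. This region is common to all the manifolds $S(F_0,m)\sqcup(M\cup U_0)$, so we may replace $E$ by that image.

After shrinking $I$, the part of $E$ over the neck of $\widehat\Sigma_0$ is $E'\times T^*I$. It is attached near $\Lambda_\pm\times I$ by the contact maps
\[
e^\pm_\tau(b,x,y)=\big(R^{\mp\tau(x)}b,\ x,\ y\pm\tau'(x)\big)\in B\times T^*I,
\]
with $\tau(x)=x$. Here we have absorbed constants by replacing $\Lambda_\pm$ with Reeb translates. By Sard's theorem, the lengths of the Reeb chords between two isotropic submanifolds form a null set. So after moving the origin of $I$ and translating again, we may assume that $\Lambda_+\cap\Lambda_-=\emptyset$. Choose $\epsilon>0$ with $[-\epsilon,\epsilon]\subset I$ such that
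\begin{equation}\label{eq:disjoint}
R^{-c}\Lambda_+\cap R^{c}\Lambda_-=\emptyset\qquad\text{for }|c|\le\epsilon .
\end{equation}

\emph{Step 3: inserting the genus periodically.}
By \eqref{eq:disjoint}, we may change $\tau$ inside $(-\epsilon,\epsilon)$ in any way that keeps $|\tau|\le\epsilon$ there, and the attaching map of $E$ remains an embedding near the locus.

Fix a function $\tau_0$ with compact support in $(0,1)$ such that $|\tau_0|\le\epsilon$ and $\tau_0'(\frac12)>0$. Fix a disk $\mathbb D\subset T^*(0,1)$ around $(\frac12,0)$ that misses the graphs of $\pm\tau_0'$. Divide $[-\frac\epsilon2,\frac\epsilon2]$ into $m$ equal intervals, with midpoints $x_1,\dots,x_m$. Identify the cotangent bundle of each interval with $T^*[0,1]$ by the cotangent lift of the increasing affine map. Let $\tau_m$ equal $\tau_0$ on each interval. On the rest of $I$, define $\tau_m$ independently of $m$, so that it vanishes near $\pm\frac\epsilon2$, equals $x$ for $|x|\ge\epsilon$, and has $|\tau_m|\le\epsilon$ in between.

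Along the linear path from $\tau=x$ to $\tau=\tau_m$, we always have $\tau'(x_j)>0$. So the locus stays away from $B\times D_j$, for sufficiently small disks $D_j$ around the points $(x_j,0)$. Replace each $D_j$ by a one-holed torus of the same area, and extend the Liouville form over it. This turns $\widehat\Sigma_0$ into $\widehat\Sigma_m$. Attaching $E$ with $\tau=x$ gives $Y_m$, and hence so does attaching it with $\tau=\tau_m$.

Two Liouville forms on an oriented surface that agree near the boundary are joined by a linear path. By Gray's theorem, we may therefore assume that each of the $m$ copies of $\mathbb D$ has been replaced by the same one-holed torus.

Near the endpoints of the $m$ intervals we have $\tau_m=0$. So $Y_m$ has $m+1$ separating necks. Their cross-section is $F_0$ with $E'$ attached along $\Lambda_+\cup\Lambda_-$. The $m$ pieces between consecutive necks are identical and do not involve $M$. The two outer pieces are independent of $m$, and the left one contains $M$. By \ref{S3}, $Y_m$ is a chain of the required form.
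\end{proof}

\subsection{Maximal contact manifolds}

We can now complete the proof of Theorem \ref{thm:max}.

\begin{theorem}\label{thm:max2}
For every $n\ge3$ there are a connected Weinstein domain $G^{2n-2}$ and an integer $m_0$ such that $Y\le S(G,m_0)$ for every closed contact manifold $Y^{2n-1}$.
\end{theorem}

\begin{proof}
By induction, starting from Theorem \ref{thm:three}, there is a maximal contact manifold $B=\partial F_0$ of dimension $2n-3$. Let $G'$ and $h$ be given by Proposition \ref{prop:key}.

Let $(G_0;w)$ be given by Theorem \ref{thm:fiber2}. By Proposition \ref{prop:genus}, $(\OB(G_0,w),G_0)\le(S(G,h_0),G_0)$ for some $G$ and $h_0$. We enlarge $G$ so that it is connected and contains $G'$. Summing $N$ copies of this inequality gives
\begin{equation}\label{eq:cofinal}
\partial(G_0;w^N)\le S(G,h_0N).
\end{equation}
By Theorems \ref{thm:laz}(b) and \ref{thm:fiber2}(a), every closed contact $(2n-1)$-manifold therefore lies below $S(G,m)$ for some $m$. Since $S(G,m)\le S(G,m+1)$, it remains to bound this one sequence.

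\emph{Halving the genus.}
Since $B$ is maximal, it has a Weinstein filling $F$ that contains the disjoint union of $2h$ copies of $G$ as a subdomain. The product of this inclusion with $\Sigma_m$ is a cobordism from $2h$ copies of $S(G,m)$ to $S(F,m)$. Its locus lies over the skeleton of $\Sigma_m$. So it carries the pages of these copies to markings in $\{p>2\}\subset S(F,m)$ that are independent of $m$.

Perform $2h-1$ sums along such pages, so as to join the copies into $S(G,2hm)$, and keep one more page as a marking. Performing the same sums in $S(F,m)$ changes only the piece $\{p\ge2\}$. It becomes a marked manifold $(M,G)$ that is independent of $m$, and
\[
(S(G,2hm),G)\le(M\cup U_m,G).
\]
Apply Proposition \ref{prop:key} to $M$, and put $T=J\#_{G'}S(G,0)$. This manifold has two markings by $G$: a left one in $M$ and a right one in $S(G,0)$. Since
\[
J\#_{G'}S(G',hm)\le J\#_{G'}S(G,hm)=T\#_GS(G,hm),
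\]
we obtain
\begin{equation}\label{eq:half}
(S(G,2hm),G)\le(T\#_GS(G,hm),G)\qquad\text{for all }m\ge1 .
\end{equation}
Here the sum uses the right marking of $T$, and the result is marked by the left one.

\emph{Removing the extra pieces.}
Because \eqref{eq:half} respects the markings, it can be iterated. For all $j\ge1$ this gives
\[
S(G,2^jh)\le S(G,0)\#T^j\#S(G,h).
\]
By Corollary \ref{cor:chain}, the chain lies below $J'\#_{G_1}S(G_1,h_1j)$, where $J'$, $G_1$ and $h_1$ are independent of $j$. Applying Proposition \ref{prop:genus} to $(J',G_1)$, we find $G_2$ and $C_1$ such that this sum lies below $S(G_2,C_1j)$ for all $j\ge1$. Now Theorem \ref{thm:fiber2}(b) and \eqref{eq:cofinal} give
\[
S(G,2^jh)\le S(G_2,C_1j)\le\partial(G_0;w^{C_2j})\le S(G,h_0C_2j),
\]
where $C_2$ is independent of $j$.

Choose $j_0$ such that $h_0C_2j\le2^{j-1}h$ for all $j>j_0$. Then $S(G,2^jh)\le S(G,2^{j-1}h)$ for all $j>j_0$. Hence $S(G,m)\le S(G,2^{j_0}h)$ for every $m$, and we take $m_0=2^{j_0}h$.
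\end{proof}

\begin{thebibliography}{99}

\bibitem{Av1} R.~Avdek. Liouville hypersurfaces and connect sum cobordisms. \emph{J. Symplectic Geom.} 19 (2021).

\bibitem{Av2} R.~Avdek. Symplectic mapping class relations from pencil pairs. arXiv:2404.08484.

\bibitem{BKM} R.~\.I. Baykur, M.~Korkmaz, and N.~Monden. Sections of surface bundles and Lefschetz fibrations. \emph{Trans. Amer. Math. Soc.} 365 (2013).

\bibitem{BV} R.~\.I. Baykur and J.~Van Horn-Morris. Families of contact 3-manifolds with arbitrarily large Stein fillings. With an appendix by S.~Lisi and C.~Wendl. \emph{J. Differential Geom.} 101 (2015).

\bibitem{BEM} M.~S. Borman, Y.~Eliashberg, and E.~Murphy. Existence and classification of overtwisted contact structures in all dimensions. \emph{Acta Math.} 215 (2015).

\bibitem{BCS} J.~Bowden, D.~Crowley, and A.~I. Stipsicz. The topology of Stein fillable manifolds in high dimensions, II. \emph{Geom. Topol.} 19 (2015).

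\bibitem{BCHH} J.~Breen, A.~Christian, K.~Honda, and Y.~Huang. Convex hypersurface theory in contact topology. arXiv:1907.06025.

\bibitem{BHH} J.~Breen, K.~Honda, and Y.~Huang. The Giroux correspondence in arbitrary dimensions. arXiv:2307.02317.

\bibitem{BRW} J.~Breen, A.~Roy, and L.~Wang. Regular Lagrangians in Lefschetz fibrations. arXiv:2510.12170.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg. \emph{From Stein to Weinstein and back}. Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{El} Y.~Eliashberg. Weinstein manifolds revisited. \emph{Proc. Sympos. Pure Math.} 99 (2018).

\bibitem{EH} J.~B. Etnyre and K.~Honda. On symplectic cobordisms. \emph{Math. Ann.} 323 (2002).

\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton Univ. Press, 2012.

\bibitem{GP} E.~Giroux and J.~Pardon. Existence of Lefschetz fibrations on Stein and Weinstein domains. \emph{Geom. Topol.} 21 (2017).

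\bibitem{Gu} L.~Guth. Symplectic embeddings of polydisks. \emph{Invent. Math.} 172 (2008).

\bibitem{Laz} O.~Lazarev. Maximal contact and symplectic structures. \emph{J. Topol.} 13 (2020). Numbering follows the 2018 version, arXiv:1810.11728.

\bibitem{Mi} J.~Milnor. On the cobordism ring $\Omega^*$ and a complex analogue, I. \emph{Amer. J. Math.} 82 (1960).

\bibitem{Oba} T.~Oba. Higher-dimensional contact manifolds with infinitely many Stein fillings. \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{Se} P.~Seidel. A biased view of symplectic cohomology. In \emph{Current developments in mathematics, 2006}. Int. Press, 2008.

\bibitem{Zh} Z.~Zhou. A note on contact manifolds with infinite fillings. arXiv:2304.11804.

\end{thebibliography}

\end{document}
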